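\documentclass[english,12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[The constant in Minkowski's approximation theorem]{Badly approximable points in high dimension and the constant in Minkowski's approximation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a norm on $\R^n$ with unit ball $K$. By Minkowski's theorem, every $\theta\in\R^n$ satisfies
$\liminf_{q\to\infty}q\min_{p\in\Z^n}N(q\theta-p)^n\leq 2^n/\vol(K)$.
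The classical examples of badly approximable points miss this bound by a factor at least exponential in $n$. We prove that, as a statement about all norms, the bound is best possible up to a factor $O(n\log^3n)$. The norm that shows this is within a factor $2+o(1)$ of the Euclidean one. The main step is the construction of a diagonal orbit in the space of lattices that stays forever close to only $O(n\log^3n)$ lattices, which behave on average like random ones. This number is optimal up to the logarithms.
\end{abstract}

\maketitle

\section{Introduction}

Dirichlet's theorem on simultaneous approximation has a version for every norm. Let $N$ be a norm on $\R^n$ with unit ball $K_N$, and for $\theta\in\R^n$ put
$$
c_N(\theta)=\frac{\vol(K_N)}{2^n}\,\liminf_{q\to\infty}\ q\min_{p\in\Z^n}N(q\theta-p)^n .
$$
This number does not change when $N$ is multiplied by a constant. Minkowski's convex body theorem, applied to cylinders over dilates of $K_N$, gives
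\begin{equation}\label{Minkowski}
c_N(\theta)\leq 1\qquad\text{for all $N$ and $\theta$}.
\end{equation}
The point $\theta$ is badly approximable if $c_N(\theta)>0$.

The constant has a simple meaning in twisted approximation, where one studies how the multiples of $\theta$ approach a target $\eta$ on the torus. If $c<c_N(\theta)$ and $Q$ is large, then the $N$-balls of volume $c/Q$ centred at $\theta,2\theta,\ldots,Q\theta$ are disjoint in $\R^n/\Z^n$. Thus, at every large scale, a proportion $c$ of the targets is hit exactly once and no target is hit twice. A large value of $c_N(\theta)$ means that a single rotation produces dense packings at all scales.

The size of the set of badly approximable points is by now well understood. Bengoechea and Moshchevitin \cite{BM} proved that its weighted twisted analogues have full Hausdorff dimension for every $\theta$. The weighted homogeneous sets are hyperplane absolute winning, by Beresnevich, Nesharim and Yang \cite{BNY} for vectors and by Wu \cite{Wu} for matrices. These results provide some positive constant. The older question of how large the constant can be has proved much more resistant.

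For $n=1$ the answer is Hurwitz's $1/\sqrt5$. Davenport and Mahler \cite{DM} found the answer for the Euclidean plane. For the maximum norm, \eqref{Minkowski} was improved by bounded factors by Minkowski himself, Blichfeldt \cite{Bl} and Spohn \cite{Sp}; see also Moshchevitin \cite{Mo}. In the other direction, Furtw\"angler \cite{Fu}, Davenport \cite{Da} and Cassels \cite{Ca} obtained lower bounds from number fields of degree $n+1$. Accounts of this work and its refinements are in \cite{Sz,No,Bas}. All the published lower bounds that we know of, for any norm, are at least exponentially small in $n$. For the Euclidean norm this cannot be avoided: by the packing interpretation above and the bound of Kabatiansky and Levenshtein \cite{KL}, its constants are at most $2^{-0.599n}$ for large $n$. This leaves the question of whether the factor $2^n$ in Minkowski's approximation theorem is of the right order.

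We show that it is, up to a factor $n^{1+o(1)}$. We write $|\cdot|$ for the Euclidean norm.

\begin{theorem}\label{main}
There is an absolute constant $\kappa>0$ such that for every sufficiently large $n$ there is a norm $N$ on $\R^n$, with $|x|\leq N(x)\leq(2+O(1/n))|x|$, for which
$$
c_N(\theta)\geq\frac{\kappa}{n\log^3n}
$$
on a dense set of points $\theta\in\R^n$.
\end{theorem}

Some distortion of the Euclidean norm is necessary. By the bound just quoted, the factor $2$ in the theorem cannot be replaced by a constant less than $2^{0.599}=1.51\ldots$. The norm $N$ is produced by the proof, so the theorem says nothing about a prescribed norm such as the maximum norm. We also leave open whether $\sup_{N,\theta}c_N(\theta)$ tends to zero.

At a single scale Minkowski's theorem is sharp for a simple reason: every lattice tiles space by its Voronoi cell. The difficulty is that one convex body must serve at infinitely many scales. We overcome it by finding points $\theta$ whose geometry takes, up to a small error, only $n^{1+o(1)}$ different shapes.

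To state this, let $X$ be the space of unimodular lattices in $\R\times\R^n$, with its invariant probability measure $\mu$. Put
$$
a=\begin{pmatrix}e^{-1}&0\\0&e^{1/n}I_n\end{pmatrix},\qquad
u(\theta)=\begin{pmatrix}1&0\\ \theta&I_n\end{pmatrix}.
$$
As in Dani's correspondence \cite{Dani}, the lattice $a^ku(\theta)\Z^{n+1}$ describes the approximations to $\theta$ with denominators of size $e^k$. For a matrix, $|\cdot|$ is the operator norm. For $\F\subset X$ let
$$
\U(\F)=\{gL:\ L\in\F,\ g\in\SL_{n+1}(\R),\ |g-I|\leq n^{-2}\}.
$$

\begin{theorem}\label{orbit}
There is an absolute constant $C$ such that the following holds for all sufficiently large $n$. For every Borel function $\Phi:X\to[0,\infty)$ with $0<\int\Phi\,d\mu<\infty$ there is a set $\F\subset X$ with
$$
\#\F\leq Cn\log^3n,\qquad \sum_{L\in\F}\Phi(L)\leq Cn\log^3n\int\Phi\,d\mu,
$$
and a dense set of $\theta\in\R^n$ such that $a^ku(\theta)\Z^{n+1}\in\U(\F)$ for all large integers $k$.
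\end{theorem}

The size of $\F$ is optimal up to the logarithms: we show at the end of Section 5 that always $\#\F\geq n/2$.

The proof runs as follows. We first show that two typical lattices can be joined, with errors of size about $\delta$, by a piece of orbit of length $O(n\log(1/\delta))$ along which $\Phi$ has its expected size. This gives approximate loops at a base lattice. If one runs through such loops forever, the errors in the expanding and contracting directions are harmless, but those in the $n^2$ directions that commute with $a$ accumulate. We build small deliberate errors into $O(\log n)$ loops and use their commutators to cancel this drift. Finally, the unit ball of $N$ is essentially the common part of a Euclidean ball and one Voronoi cell for each member of $\F$. A suitable choice of $\Phi$ ensures that it keeps half the volume of the ball.

Several familiar ideas enter. The passage from approximate to true orbits follows Anosov's shadowing argument. Commutators are used to make fine corrections as in the Solovay--Kitaev algorithm \cite{DN}. Estimating the part of a ball outside a random Voronoi cell by a sum over caps is standard in coding theory \cite{Po}.

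Section 2 collects notation and known facts. The loops are constructed in Section 3 and the corrections in Section 4. Theorem \ref{orbit} is proved in Section 5 and Theorem \ref{main} in Section 6. Throughout, $n$ is large, $d=n+1$, and all implied constants are absolute.

\section{The space of lattices}

Let $G=\SL_d(\R)$. We write points of $\R^d$ as $(t,x)$ with $t\in\R$ and $x\in\R^n$. The Frobenius norm of a matrix is $|\cdot|_F$. For $\beta\in\R^n$ and an invertible $n\times n$ matrix $D$ put
$$
p(\beta,D)=\begin{pmatrix}1/\det D&\beta^{\top}\\0&D\end{pmatrix},\qquad m(D)=p(0,D).
$$
With $\lambda=e^{1+1/n}$ we have
\begin{equation}\label{conj}
au(w)a^{-1}=u(\lambda w),\qquad ap(\beta,D)a^{-1}=p(\beta/\lambda,D).
\end{equation}
An element of $G$ with $\alpha\neq0$ factors as
\begin{equation}\label{factor}
\begin{pmatrix}\alpha&\beta^{\top}\\ \gamma&D\end{pmatrix}
=u(\gamma/\alpha)\,p(\beta,D-\gamma\beta^{\top}/\alpha).
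\end{equation}

We fix the parameters
\begin{gather*}
\ell=\lceil\log_2n\rceil,\qquad \sigma=n^{-20},\qquad \rho=\sigma^{\ell+1},\\
\delta=\rho^3,\qquad \epsilon=n^3\delta,\qquad T=\lceil10n\log(1/\delta)\rceil .
\end{gather*}
Thus $\delta<n^{-100}$ and $T\ll n\log^2n$.

We use the following known facts.

\medskip
\textbf{Fact 1} (Minkowski, Siegel \cite{Si}). Let $\nu$ be the Haar measure on $G$ obtained by dividing Lebesgue measure on matrices by $d(\det)$. The $\nu$-volume of $X$ is $\zeta(2)\cdots\zeta(d)<3$. For every Borel function $f\geq0$ on $\R^d$,
$$
\int_X\sum_{v\in L\setminus\{0\}}f(v)\,d\mu(L)=\int_{\R^d}f.
$$
Moreover, passage to the dual lattice $L^*$ preserves $\mu$.

\medskip
\textbf{Fact 2} (Banaszczyk \cite{Ban}). If a lattice in $\R^k$ has no nonzero vector shorter than $s$, then its dual has $k$ independent vectors of length at most $k/s$.

\medskip
\textbf{Fact 3} (\cite{CHH}, \cite[Chapter V]{HT}). Let $\pi$ be a unitary representation of $\SL_2(\R)\ltimes\R^2$ with no nonzero $\R^2$-fixed vector. If $v,v'$ are unit eigenvectors of $\mathrm{SO}(2)$, then for $s\geq0$
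$$
|\langle\pi(\mathrm{diag}(e^{-s},e^s))v,v'\rangle|\ll(1+s)e^{-s}.
$$

\medskip
\textbf{Fact 4} (\cite[Section 2]{KM}). Let $O\subset X$ and $J\subset\R^n$ be nonempty and open. For every large $k$ there is $\theta\in J$ with $a^ku(\theta)\Z^d\in O$.

\medskip
We will also use that the covering radius of a lattice in $\R^k$ is at most half the sum of the lengths of any $k$ independent lattice vectors.

\begin{defn}
A lattice $L\in X$ is \emph{thick} if neither $L$ nor $L^*$ has a nonzero vector shorter than $1/2$. Otherwise it is \emph{thin}.
\end{defn}

By Fact 1 the thin lattices have measure at most twice the volume of a ball of radius $1/2$ in $\R^d$, which is less than $n^{-3}$. By Fact 2, a thick lattice and its dual each have $d$ independent vectors of length at most $2d$.

Let $r_\varphi\in G$ be the rotation by the angle $\varphi$ in the $(t,x_1)$-plane. Define operators on $L^2(X)$ by
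$$
Af(L)=f(a^{-1}L),\qquad Pf(L)=\frac1{2\delta}\int_{-\delta}^{\delta}f(r_\varphi L)\,d\varphi .
$$

\begin{lemma}\label{mixing}
For $f\in L^2(X)$ we have
$$
\Big\|PA^TPf-\int f\,d\mu\Big\|_2\ll\delta^{-1}e^{-T/3}\|f\|_2 .
$$
\end{lemma}

\begin{proof}
We may assume that $f$ has mean zero. The copy of $\SL_2(\R)$ acting on $(t,x_1)$ lies in a subgroup $\SL_2(\R)\ltimes\R^2$ of $G$. By Moore's ergodicity theorem, Fact 3 applies to the functions of mean zero. With $s=T(1+1/n)/2$, the matrix $a^T$ is the product of $\mathrm{diag}(e^{-s},e^s,1,\ldots,1)$ and a matrix commuting with this $\SL_2(\R)$.

Let $f'$ also have mean zero, and decompose $f=\sum f_k$ and $f'=\sum f'_k$ into eigenvectors of the rotations. The operator $P$ multiplies the $k$th component by $\chi_k=\sin(k\delta)/(k\delta)$, and $\sum_k\chi_k^2=\pi/\delta$. Hence
\begin{align*}
|\langle A^TPf,Pf'\rangle|&\ll(1+s)e^{-s}\sum_k|\chi_k|\,\|f_k\|_2\sum_k|\chi_k|\,\|f'_k\|_2\\
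&\ll\delta^{-1}e^{-T/3}\|f\|_2\|f'\|_2
\end{align*}
by the Cauchy--Schwarz inequality.
\end{proof}

\section{The loops}

A ball of radius $\delta$ in $X$ has measure roughly $\delta^{n^2}$, so Lemma \ref{mixing} alone needs time of order $n^2\log(1/\delta)$ to spread it over $X$. We save a factor $n$ by first counting lattice points.

\subsection{The spreading of a small ball}

Let $W=[-\delta^2,\delta^2]^n$. Let $\Omega$ be the set of matrices $h=p(\beta,D)u(b)$ in which all entries of $\beta$, $D-I$ and $b$ are at most $\delta$ in absolute value. Such matrices satisfy $|h-I|\leq\epsilon$.

The lower left block of $h$ is $Db$, and the derivative of the determinant with respect to the upper left entry is $\det D$. Therefore $d\nu=d\beta\,dD\,db$ in these coordinates, and
\begin{equation}\label{volOmega}
\nu(\Omega)=(2\delta)^{nd+n}.
\end{equation}

\begin{lemma}\label{spread}
Let $L$ be thick. Choose $w\in W$ and $h\in\Omega$ uniformly and independently. Then the law of $ha^Tu(w)L$ has a density with respect to $\mu$ which is at most $\delta^{-4n}$ at every thick lattice.
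\end{lemma}

\begin{proof}
Put $R=e^{T/n}\geq\delta^{-10}$, and let $L'$ be thick. For $y\in G$ let
$$
W_y=\{w\in W:\ y\in\Omega a^Tu(w)\}.
$$
By Fact 1 the density at $L'$ is at most
\begin{equation}\label{density}
\frac{3}{\nu(\Omega)\vol(W)}\sum_{y\in G,\ yL=L'}\vol(W_y).
\end{equation}
If $w,w'\in W_y$, then $u(\lambda^T(w-w'))\in\Omega^{-1}\Omega$ by \eqref{conj}, so $|w-w'|\leq\lambda^{-T}$. Hence
\begin{equation}\label{Wy}
\vol(W_y)\leq\lambda^{-nT}=R^{-nd}.
\end{equation}
It remains to count the set $\mathcal Y$ of those $y$ with $yL=L'$ and $W_y\neq\emptyset$. We do so by restricting them to a hyperplane.

The lattice $L^*$ has a point within distance $d^2$ of $(2d^2,0)$. Dividing it by an integer gives a primitive vector $\xi=(\xi_0,\xi')\in L^*$ with $|\xi'|\leq\xi_0\leq3d^2$. Since $|\xi|\geq1/2$, we have $\xi_0\geq1/3$. The hyperplane $\xi^\perp$ is the image of the map
$$
\iota(x)=(\tau(x),x),\qquad \tau(x)=-\xi'\cdot x/\xi_0,
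$$
and $|\tau(x)|\leq|x|$. The lattice $L\cap\xi^\perp$ has covolume $|\xi|$, so $\Gamma=\iota^{-1}(L)$ is a lattice in $\R^n$ of covolume $\xi_0$. It has no nonzero vector shorter than $1/3$.

We claim that $y\mapsto y\iota$ is injective on $\mathcal Y$. Suppose that $y=ha^Tu(w)$ and $y'=h'a^Tu(w')$ belong to $\mathcal Y$ and agree on $\xi^\perp$. Then $y'^{-1}y$ is an automorphism of $L$ of determinant one fixing $\xi^\perp$ pointwise. As $\xi$ is primitive, it has the form $v\mapsto v+(\xi\cdot v)\iota(z)$ with $z\in\Gamma$. For $v=(1,0)$ we get
$$
yv-y'v=\xi_0\,y'\iota(z).
$$
The left side has length $O(R\sqrt n\,\delta^2)$. The right side has length at least $\xi_0R|z|/4$. Thus $|z|<1/3$, so $z=0$ and $y=y'$.

For $y\in\mathcal Y$ the $d\times n$ matrix $y\iota$ maps $\Gamma$ into $L'$. It therefore lies in the lattice $L'\otimes\Gamma^*$, which has covolume $\xi_0^{-d}$. By Fact 2 this lattice has $nd$ independent elements of Frobenius norm at most $6nd$. So its covering radius is at most $n^5$. On the other hand,
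$$
R^{-1}a^Tu(w)\iota(x)=(0,x)+O(\sqrt n\,\delta^2|x|),
$$
and $h=p(\beta,D)u(b)$ maps $(0,x)$ to $(\beta\cdot x,Dx)$. So all the matrices $y\iota$ lie in one cube of side $2\delta R(1+O(n\delta))$. The same is true of their Voronoi cells in $L'\otimes\Gamma^*$, because $n^5\leq\delta^2R$. Comparing volumes, we find
$$
\#\mathcal Y\leq\xi_0^d(2\delta R)^{nd}(1+O(n\delta))^{nd}\ll(3d^2)^d(2\delta R)^{nd}.
$$
Together with \eqref{volOmega} and \eqref{Wy}, this bounds \eqref{density} by $O((3d^2)^d\delta^{-3n})$, which is less than $\delta^{-4n}$.
\end{proof}

\subsection{Chains of small cost}

Let $\Phi$ be as in Theorem \ref{orbit}. We may assume that $\int\Phi\,d\mu=1$. Let $\Psi=\Phi$ on thick lattices and $\Psi=\Phi+n^3$ on thin ones. Then $\int\Psi\,d\mu\leq2$.

\begin{defn}
A \emph{chain} is a finite sequence of lattices in which each step is either a \emph{flow step} $L\to aL$, or a \emph{jump} $L\to hL$ with a specified $h\in G$ satisfying $|h-I|\leq\epsilon$. Its \emph{cost} is the sum of $\Psi$ over its terms.
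\end{defn}

The \emph{random chain from $L$} applies successively
$$
u(w),\quad \underbrace{a,\ldots,a}_{T},\quad h,\quad r_\varphi,\quad \underbrace{a,\ldots,a}_{T},\quad r_{\varphi'},
$$
where $w\in W$, $h\in\Omega$ and $\varphi,\varphi'\in[-\delta,\delta]$ are uniform and independent. The \emph{random chain to $L$} is obtained from the random chain from $L^*$ by dualizing every term and reversing the order. This operation turns flow steps into flow steps, and a jump $h$ into the jump $h^{\top}$.

Let $c^+(L)$ and $c^-(L)$ be the expected costs of these two chains. The matrices applied do not depend on $L$, and $\mu$ is invariant. Hence
\begin{equation}\label{meancost}
\int c^{\pm}\,d\mu\leq2(2T+5).
\end{equation}

\begin{lemma}\label{half}
Suppose that $c^+(L)\leq n^2$. Then the final terms of those realizations of the random chain from $L$ whose cost is at most $10c^+(L)$ form a set of measure at least $4/5$. The same holds for $c^-$ and the initial terms of the random chain to $L$.
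\end{lemma}

\begin{proof}
Call the set $E$. It is a continuous image of a Borel set, so it is measurable. Since $\Psi(L)\leq c^+(L)<n^3$, the lattice $L$ is thick.

By Markov's inequality, with probability at least $9/10$ the cost is at most $10c^+(L)<n^3$. In that event the intermediate term $ha^Tu(w)L$ is thick and the final term lies in $E$. Let $f$ be the density of this intermediate term, multiplied by the indicator function of the thick lattices. Then
$$
\frac9{10}\leq\int_EPA^TPf\,d\mu .
$$
We have $\int f\,d\mu\leq1$, and so $\|f\|_2\leq\delta^{-2n}$ by Lemma \ref{spread}. Also $e^{-T/3}\leq\delta^{3n}$. By Lemma \ref{mixing} the last integral is at most $\mu(E)+O(\delta^{n-1})$. This proves the first assertion.

The second is the first applied to $L^*$ and the function $M\mapsto\Psi(M^*)$, which is also at least $n^3$ on thin lattices.
\end{proof}

\begin{prop}\label{loops}
Let $\G$ be a nonempty set of at most $4\ell+6$ invertible $n\times n$ matrices. There are a lattice $L_*$ and, for each $H\in\G$, a chain from $L_*$ to $m(H)L_*$ with $4T$ flow steps and $8$ jumps, such that the total cost of all these chains is $O(n\log^3n)$.
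\end{prop}

\begin{proof}
By \eqref{meancost} and the invariance of $\mu$, there is $L_*$ with
$$
\sum_{H\in\G}\big(c^+(L_*)+c^-(m(H)L_*)\big)\leq4(2T+5)\,\#\G\ll n\log^3n .
$$
In particular each term is at most $n^2$. Fix $H$, and apply Lemma \ref{half} to the chain from $L_*$ and to the chain to $m(H)L_*$. The two sets obtained have measure at least $4/5$, so they have a common point. Joining two realizations at this point gives a chain of cost at most $10c^+(L_*)+10c^-(m(H)L_*)$.
\end{proof}

We call this chain, followed by the \emph{closing step} $m(H)L_*\to L_*$, the \emph{loop of $H$}.

\section{The correcting set $\G$}

We now choose $\G$. Its elements must be few and close to the identity, and short products of them must move in all $n^2$ directions.

Let $E_{ij}$ be the $n\times n$ matrix units, and let $J=\{2,\ldots,n\}$. Consider the $2\ell$ subsets $S\subset J$ obtained by prescribing one of the $\ell$ binary digits of $j-1$. Every singleton in $J$ is an intersection of $\ell$ of them. Let $\G$ consist of the matrices
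$$
I+\sigma\sum_{j\in J}E_{1j},\qquad I+\sigma\sum_{j\in J}E_{j1},\qquad I+\rho^2E_{11},\qquad \Delta_S=I+\sigma\sum_{j\in S}E_{jj},
$$
together with their inverses. Then $\#\G\leq4\ell+6$, the set $\G$ is closed under inversion and transposition, and $|H-I|_F\leq n\sigma$ for $H\in\G$.

\begin{lemma}\label{words}
For all $1\leq i,j\leq n$ and either sign, there is a product of at most $24n^2$ elements of $\G$ which equals $I\pm\rho^2E_{ij}+O(\rho^3)$ in the Frobenius norm.
\end{lemma}

\begin{proof}
By taking inverses it is enough to treat the plus sign. The case $i=j=1$ is clear.

For a vector $v$ supported on $J$ put $U(v)=I+\sum_jv_jE_{1j}$. Then $U(v)U(v')=U(v+v')$, and
$$
\Delta_S^{-1}U(v)\Delta_S\,U(v)^{-1}=U(\sigma v_S),
$$
where $v_S$ agrees with $v$ on $S$ and vanishes elsewhere. Start from the first matrix in the list defining $\G$, and apply this identity $s$ times. The result is a product of $3\cdot2^s-2$ elements of $\G$. If $s\geq\ell$, the sets $S$ can be chosen with intersection $\{j\}$, and then the product is $I+\sigma^{s+1}E_{1j}$.

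Taking $s=\ell$ and $s=2\ell+1$, we obtain $I+\rho E_{1j}$ with at most $6n$ factors, and $I+\rho^2E_{1j}$ with at most $24n^2$ factors. Transposition gives the same for $E_{j1}$. Finally, for $i,j\in J$,
\begin{multline*}
(I+\rho E_{i1})(I+\rho E_{1j})(I-\rho E_{i1})(I-\rho E_{1j})\\
=I+\rho^2(E_{ij}-E_{1j}E_{i1})+O(\rho^3).
\end{multline*}
If $i\neq j$, this is the required product. If $i=j$, we multiply it by $I+\rho^2E_{11}$.
\end{proof}

\section{The orbit inside $\U(\F)$}

Apply Proposition \ref{loops} to the set $\G$ of Section 4, and let $\F$ be the set of all lattices occurring in the loops. Both $\#\F$ and $\sum_{L\in\F}\Phi(L)$ are $O(n\log^3n)$.

\begin{prop}\label{shadow}
Let $p_0=p(\beta_0,D_0)$, where $|\beta_0|<\epsilon$ and $|D_0-I|_F<\rho^2$. There is $w_0\in\R^n$ with $|w_0|\leq1$ such that $a^ku(w_0)p_0L_*\in\U(\F)$ for all integers $k\geq0$.
\end{prop}

\begin{proof}
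We run through an infinite succession of loops, chosen below. This gives a sequence $L_0=L_*,L_1,L_2,\ldots$ in $\F$. Along with it we define matrices $p_s=p(\beta_s,D_s)$ and vectors $b_s\in\R^n$.
\begin{itemize}
\item At a flow step, put $p_{s+1}=ap_sa^{-1}$ and $b_s=0$. Thus $\beta_{s+1}=\beta_s/\lambda$ and $D_{s+1}=D_s$.
\item At the closing step of the loop of $H$, put $p_{s+1}=p_sm(H)$ and $b_s=0$. Thus $\beta_{s+1}=H^{\top}\beta_s$ and $D_{s+1}=D_sH$.
\item At a jump $L_{s+1}=hL_s$, use \eqref{factor} to write $p_sh^{-1}=u(b_s)p_{s+1}$. As long as $|p_s-I|\leq1/10$, this is possible and
\begin{equation}\label{jump}
|b_s|+|\beta_{s+1}-\beta_s|+|D_{s+1}-D_s|\ll\epsilon .
\end{equation}
\end{itemize}
By construction,
\begin{equation}\label{relation}
\begin{aligned}
p_{s+1}L_{s+1}&=ap_sL_s&&\text{at a flow step},\\
u(b_s)p_{s+1}L_{s+1}&=p_sL_s&&\text{at every other step}.
\end{aligned}
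\end{equation}
The estimates of the next two steps are proved together, by induction on $s$. They give $|p_s-I|\ll n^{-16}$, so that \eqref{jump} always applies.

\medskip
\textbf{Step 1: the vectors $\beta_s$.} During one loop the jumps add $O(\epsilon)$ to $\beta_s$. The flow steps multiply its initial value by $\lambda^{-4T}$, and the closing step at most doubles its length. Hence $|\beta_s|\ll\epsilon$ throughout, whichever loops are chosen.

\medskip
\textbf{Step 2: the matrices $D_s$.} We choose the loops in rounds, so that at the start of each round $Y=D_s-I$ satisfies
\begin{equation}\label{invariant}
|Y|_F\leq3n\rho^2 .
\end{equation}
This holds for $s=0$. At the start of a round, take an entry $Y_{ij}$ of largest absolute value, so that $|Y_{ij}|\geq|Y|_F/n$. Choose $\omega=\pm1$ with $\omega Y_{ij}\geq0$. By Lemma \ref{words} there are $H_1,\ldots,H_M\in\G$, with $1\leq M\leq24n^2$, such that
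$$
H_1\cdots H_M=I-\omega\rho^2E_{ij}+O(\rho^3).
$$
The round consists of the loops of $H_1,\ldots,H_M$, in this order.

Every product of consecutive $H_k$ is within $O(n^3\sigma)$ of $I$ in the Frobenius norm. The round contains $8M$ jumps, and each changes $D_s$ by $O(\sqrt n\,\epsilon)$ in that norm. Their total effect is therefore $O(n^6\delta)$. It follows that $|D_s-I|_F\ll n^3\sigma=n^{-17}$ throughout the round. Together with Step 1, this gives $|p_s-I|\ll n^{-16}$.

At the end of the round $Y$ has been replaced by
$$
Y'=Y-\omega\rho^2E_{ij}+Z,\qquad |Z|_F\ll n\rho^4+\rho^3+n^6\delta .
$$
In particular $|Z|_F\leq\rho^2/(2n)$. If $|Y|_F<n\rho^2$, then $Y'$ plainly satisfies \eqref{invariant}. Otherwise
$$
|Y-\omega\rho^2E_{ij}|_F^2\leq|Y|_F^2-\frac{2\rho^2}{n}|Y|_F+\rho^4\leq\Big(|Y|_F-\frac{\rho^2}{2n}\Big)^2,
$$
and so $|Y'|_F\leq|Y|_F$. In both cases \eqref{invariant} holds at the start of the next round.

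\medskip
\textbf{Step 3: the true orbit.} Let $F_s$ be the number of flow steps made before reaching $L_s$, and put
$$
w_s=-\sum_{s'\geq s}\lambda^{F_s-F_{s'}}b_{s'} .
$$
Each loop has $8$ jumps and $4T$ flow steps. So the series converges and $|w_s|\ll\epsilon$. We have $w_{s+1}=\lambda w_s$ at a flow step, and $w_{s+1}=w_s+b_s$ at every other step.

Put $\Lambda_s=u(w_s)p_sL_s$. By \eqref{conj} and \eqref{relation}, $\Lambda_{s+1}=a\Lambda_s$ at a flow step and $\Lambda_{s+1}=\Lambda_s$ otherwise. Hence the lattices $\Lambda_s$ are exactly the lattices $a^k\Lambda_0$ with $k\geq0$. Since $|u(w_s)p_s-I|\leq n^{-2}$, they all lie in $\U(\F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbit}]
Consider the lattices $u(w)p_0L_*$ with $|w|<1$ and $p_0$ as in Proposition \ref{shadow}. By \eqref{factor} they form an open set. By Fact 4, any given ball in $\R^n$ contains, for each large $k_0$, a point $\theta_0$ such that $a^{k_0}u(\theta_0)\Z^d=u(w)p_0L_*$ is of this form. Take $w_0$ from Proposition \ref{shadow}, and put
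$$
\theta=\theta_0+\lambda^{-k_0}(w_0-w).
$$
Then $a^{k_0}u(\theta)\Z^d=u(w_0)p_0L_*$, so $a^ku(\theta)\Z^d\in\U(\F)$ for all $k\geq k_0$. Since $|\theta-\theta_0|\leq2\lambda^{-k_0}$, the points $\theta$ obtained in this way are dense.
\end{proof}

We also promised to show that $\#\F\geq n/2$ whenever $\U(\F)$ contains a forward orbit. If $\#\F<n/2$, the pigeonhole principle gives a lattice $\Lambda$ and an integer $1\leq k\leq n/2$ with $a^k\Lambda=g\Lambda$, where $g\in G$ and $|g-I|\leq3n^{-2}$. Since $g^{-1}a^k$ preserves $\Lambda$, the number $\det(g^{-1}a^k-I)=\det(a^k-g)$ is an integer. But $|(a^k-I)^{-1}|\leq n$, so $a^k-g$ is the product of $a^k-I$ and a matrix within $3/n$ of the identity. Therefore
$$
0<|\det(a^k-g)|\ll(e^{1/2}-1)^n,
$$
which is impossible for large $n$.

\section{The body $K$ and a lower bound for $c_N(\theta)$}

We now prove Theorem \ref{main}. Let
$$
V=\frac{\kappa_0}{n\log^3n},
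$$
where $\kappa_0$ is a small absolute constant. Let $B\subset\R^n$ be the closed Euclidean ball of volume $V$ centred at the origin, and let $r$ be its radius. By Stirling's formula $r^2\sim n/(2\pi e)$, so $n/20\leq r^2\leq n/10$.

For $x\in\R^n$ consider the cap
$$
B_x=\{z\in B:\ z\cdot x>|x|^2/2-1\}=\{z\in B:\ |x-z|^2<|z|^2+2\}.
$$
By Fubini's theorem,
$$
\int_{\R^n}\vol(B_x)\,dx\leq V^2(1+2/r^2)^{n/2}\leq e^{20}V^2 .
$$
Define
$$
\Phi(L)=\sum_{\substack{(t,x)\in L\setminus\{0\}\\ |t|\leq2}}\big(\vol(B_x)+V\,\mathbf 1_B(x)\big).
$$
Fact 1 gives $0<\int\Phi\,d\mu\ll V^2$. Let $\F$ be the set provided by Theorem \ref{orbit}. If $\kappa_0$ is small enough, then
\begin{equation}\label{budget}
\sum_{L\in\F}\Phi(L)\leq V/2 .
\end{equation}

Let $\Xi$ be the set of all $x$ such that some $L\in\F$ has a nonzero point $(t,x)$ with $|t|\leq2$. Put
$$
K=B\setminus\bigcup_{x\in\Xi}B_x .
$$
This set is the intersection of $B$ with closed half-spaces, and $\Xi=-\Xi$. So $K$ is compact, convex and symmetric. By \eqref{budget},
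\begin{equation}\label{volK}
\vol(K)\geq V/2 .
\end{equation}
The bound \eqref{budget} also shows that no point of $\Xi$ lies in $B$. Hence $K$ contains the ball of radius $r/2-1/r$ about the origin. Let $N$ be the norm with unit ball $r^{-1}K$. Then
$$
|x|\leq N(x)\leq(1/2-r^{-2})^{-1}|x|=(2+O(1/n))|x| .
$$

\begin{lemma}\label{empty}
No lattice in $\U(\F)$ has a nonzero point in $[-1,1]\times2K$.
\end{lemma}

\begin{proof}
Suppose that $(t',x')=g(t,x)$ is such a point, where $(t,x)\in L\in\F$ and $|g-I|\leq n^{-2}$. Then $|(t',x')|\leq1+2r\leq\sqrt n$. Hence
$$
|(t,x)|\leq2\sqrt n,\qquad |(t',x')-(t,x)|\leq2n^{-3/2}.
$$
In particular $|t|\leq2$, so $x\in\Xi$. Moreover,
$$
\frac{x'}2\cdot x\geq\frac{|x|^2}2-\frac2n>\frac{|x|^2}2-1 .
$$
Thus $x'/2\in B_x$, which contradicts $x'/2\in K$.
\end{proof}

Let $\theta$ belong to the dense set of Theorem \ref{orbit}. Let $q$ be a large integer and $p\in\Z^n$, and choose $k$ with $e^{k-1}<q\leq e^k$. The lattice $a^ku(\theta)\Z^d$ lies in $\U(\F)$ and contains the nonzero point
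$$
\big(e^{-k}q,\ e^{k/n}(q\theta-p)\big).
$$
By Lemma \ref{empty} we have $e^{k/n}N(q\theta-p)>2r$, and therefore
$$
q\,N(q\theta-p)^n>\frac{(2r)^n}{e}.
$$
The unit ball of $N$ has volume $r^{-n}\vol(K)$. So \eqref{volK} gives
$$
c_N(\theta)\geq\frac{\vol(K)}{e}\geq\frac{\kappa_0}{2e\,n\log^3n}.
$$
This proves Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{Ban} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. 296 (1993), 625--635.

\bibitem{Bas} Yu. Basalov, \emph{On estimating the constant of simultaneous Diophantine approximation}, arXiv:1804.05385.

\bibitem{BM} P. Bengoechea and N. Moshchevitin, \emph{Badly approximable points in twisted Diophantine approximation and Hausdorff dimension}, Acta Arith. 177 (2017), 301--314.

\bibitem{BNY} V. Beresnevich, E. Nesharim and L. Yang, \emph{$\mathbf{Bad}(\mathbf w)$ is hyperplane absolute winning}, Geom. Funct. Anal. 31 (2021), 1--33.

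\bibitem{Bl} H. F. Blichfeldt, \emph{A new principle in the geometry of numbers, with some applications}, Trans. Amer. Math. Soc. 15 (1914), 227--235.

\bibitem{Ca} J. W. S. Cassels, \emph{Simultaneous Diophantine approximation}, J. London Math. Soc. 30 (1955), 119--121.

\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988), 97--110.

\bibitem{Dani} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. 359 (1985), 55--89.

\bibitem{Da} H. Davenport, \emph{On a theorem of Furtw\"angler}, J. London Math. Soc. 30 (1955), 186--195.

\bibitem{DM} H. Davenport and K. Mahler, \emph{Simultaneous Diophantine approximation}, Duke Math. J. 13 (1946), 105--111.

\bibitem{DN} C. M. Dawson and M. A. Nielsen, \emph{The Solovay--Kitaev algorithm}, Quantum Inf. Comput. 6 (2006), 81--95.

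\bibitem{Fu} Ph. Furtw\"angler, \emph{\"Uber die simultane Approximation von Irrationalzahlen I, II}, Math. Ann. 96 (1927), 169--175; 99 (1928), 71--83.

\bibitem{HT} R. Howe and E.-C. Tan, \emph{Non-Abelian Harmonic Analysis}, Springer, New York, 1992.

\bibitem{KL} G. A. Kabatiansky and V. I. Levenshtein, \emph{Bounds for packings on a sphere and in space}, Problems Inform. Transmission 14 (1978), 1--17.

\bibitem{KM} D. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996), 141--172.

\bibitem{Mo} N. G. Moshchevitin, \emph{To the Blichfeldt--Mullender--Spohn theorem on simultaneous approximation}, Trudy Mat. Inst. Steklova 239 (2002), 268--274.

\bibitem{No} W. G. Nowak, \emph{Lower bounds for simultaneous Diophantine approximation constants}, Commun. Math. 22 (2014), 71--76.

\bibitem{Po} G. Poltyrev, \emph{On coding without restrictions for the AWGN channel}, IEEE Trans. Inform. Theory 40 (1994), 409--417.

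\bibitem{Si} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945), 340--347.

\bibitem{Sp} W. G. Spohn, \emph{Blichfeldt's theorem and simultaneous Diophantine approximation}, Amer. J. Math. 90 (1968), 885--894.

\bibitem{Sz} G. Szekeres, \emph{The $n$-dimensional approximation constant}, Bull. Austral. Math. Soc. 29 (1984), 119--125.

\bibitem{Wu} C. Wu, \emph{$\mathbf{Bad}(\mathbf r;\mathbf s)$ is hyperplane absolute winning}, arXiv:2609.22016.

\end{thebibliography}

\end{document}
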